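# Chromatic polynomials of random graphs: equidistribution and irreducibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that with probability $1-n^{-\omega(1)}$, the chromatic polynomial of $G(n,1/2)$ is $x(x-1)\cdots(x-\chi+1)$ times an irreducible polynomial whose Galois group is alternating or symmetric. This proves a conjecture of Cameron and Morgan, except for the choice between these two groups. The main step is to show that boundedly many values of the chromatic polynomial are jointly equidistributed modulo every prime $p>n$, with superpolynomially small error. Our key tool is a Fourier comparison inequality for random cliques. It loses no constant factor, so it can be applied about $n$ times in succession.

## 1. Introduction

A random integer polynomial is expected to have no factors other than those forced by its construction. For polynomials with independent coefficients, this was shown by Breuillard and Varjú [BV19] under the extended Riemann hypothesis (ERH). Unconditional results are due to Bary-Soroker, Koukoulopoulos, and Kozma [BKK23] and to Kogler [Kog26]. Eberhard [Ebe22] extended the method of [BV19] to characteristic polynomials of random matrices.

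Much less is known about the chromatic polynomial $P_G(x)$ of a random graph. It is divisible by $(x)_\chi=x(x-1)\cdots(x-\chi+1)$, where $\chi=\chi(G)$ is the chromatic number. Cameron and Morgan [CM17, Conjecture 6.1] conjectured that it is typically a product of linear factors and one irreducible factor, whose Galois group is the symmetric group. For 2-connected graphs, the two-variable Tutte polynomial is irreducible [MMN01] and the multivariate Tutte polynomial has symmetric Galois group [BCM12], but these properties need not survive specialization. For the chromatic polynomial itself, there are results on special families such as theta graphs [DM14], and almost all graphs have a non-real chromatic root [BW17]. We know of no earlier result which excludes, say, two nonlinear factors.

**Theorem 1.1.** *Fix $A>0$, let $n$ be sufficiently large, and let $G\sim G(n,1/2)$. With probability at least $1-n^{-A}$,*
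$$P_G(x)=x(x-1)\cdots(x-\chi+1)\,Q_G(x),$$
*where $Q_G$ is irreducible over $\mathbb Q$ and has Galois group $\mathrm{Alt}(n-\chi)$ or $\mathrm{Sym}(n-\chi)$.*

*Remark.* This settles the factorization part of the conjecture, and shows in addition that the linear factors are simple. The Galois part is settled only up to index two: we do not rule out the alternating group. For independent coefficients, that step has required separate methods; see [BBK26].

*Remark.* We use the recent theorem of Cureton and Thorner [CT26] that no Dedekind zeta function vanishes in $\Re s>31/32$. Any fixed zero-free half-plane, and in particular ERH, would suffice. This input appears only in Appendix A.

Following [BV19], we deduce Theorem 1.1 from the statistics of roots modulo primes of polynomial size. These are supplied by our main technical result. Write $P_G^{[b]}$ for the quotient when $P_G$ is divided by $(x)_b$, so that $P_G^{[0]}=P_G$.

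**Theorem 1.2.** *Fix integers $A,\kappa\ge1$ and let $n$ be sufficiently large. Let $p>n$ be prime, let $0\le b\le n/\log n$ be an integer, and let $f\in\mathbb F_p[x]$ be monic of degree $\kappa$ with no root in $\{b,\dots,n\}$. Then for $G\sim G(n,1/2)$ and every $g\in\mathbb F_p[x]$,*
$$\Big|\mathbb P\big[P_G^{[b]}\equiv g \bmod (p,f)\big]-p^{-\kappa}\Big|\le n^{-A}.$$

The main difficulty is a lack of linearity. A determinant or permanent is linear in each row, whereas $P_G$ has degree of order $\log n$ in the pairs at a single vertex. It is linear in the pairs joining a vertex to a clique. But cliques have size $O(\log n)$, so one such set of variables yields at best a fixed power of $1/n$, which is not enough.

We instead average over all cliques of a fixed large size. The resulting inequality, Proposition 2.3, replaces $P_G$ by a short combination of its derivatives at negligible cost. Derivatives of $P_G$ are chromatic polynomials of contractions of $G$. We iterate until only one contraction survives, whose chromatic polynomial is explicit.

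The idea of comparing a random sum with a sparser one goes back to Halász [Hal77] and Kahn, Komlós, and Szemerédi [KKS95]. It was used over finite fields by Maples [Map10], and for permanents by Hunter, Kwan, and Sauermann [HKS25].

### 1.1. Organization

Section 2 contains the comparison inequality for cliques. In Section 3 we use it to prove Theorem 1.2. Appendix A deduces Theorem 1.1, and Appendix B proves an estimate for products of random polynomials which is needed in Section 3.

Throughout, $e_p(a)=\exp(2\pi ia/p)$, and $\mathbb E_t$ denotes the average over $t\in\mathbb F_p^\times$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $n^{-\omega(1)}$. Implied constants may depend on fixed parameters, but never on $p$.

## 2. Comparison Theorem for Random Cliques

Set $h(u,w)=1$ if $uw$ is an edge and $h(u,w)=-1$ otherwise. In particular $h(u,u)=-1$.

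**Definition 2.1.** A set $X$ of $m$ vertices is *$R$-uniform* if every nonempty $Y\subseteq X$ with $|Y|\le R$ satisfies
$$\Big|\mathbb E_{u\in X}\prod_{w\in Y}h(u,w)\Big|\le m^{-1/5}.$$

We first check that uniform sets are plentiful.

**Lemma 2.2.** *Fix $R$. With overwhelming probability, every set $X$ of at least $n^{1/30}$ vertices of $G(n,1/2)$ contains an $R$-uniform subset of size at least $|X|/2$.*

*Proof.* Let $m=|X|$ and $k=\lceil\sqrt m\rceil$. Call a nonempty $Y\subseteq X$ with $|Y|\le R$ *biased* if $|\sum_{u\in X}\prod_{w\in Y}h(u,w)|>m^{4/5}/2$.

Fix $X$ and disjoint nonempty sets $Y_1,\dots,Y_k\subseteq X$ of size at most $R$. For $u\in X$ outside their union, the signs $\prod_{w\in Y_i}h(u,w)$ are independent and uniform. By Hoeffding's inequality, all the $Y_i$ are biased with probability $\exp(-\Omega(km^{3/5}))=\exp(-\Omega(m^{11/10}))$. There are $n^{O(m)}$ choices, so w.o.p. no $X$ has $k$ disjoint biased subsets.

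Now delete from $X$ a maximal disjoint family of biased sets, leaving $X'$. At most $Rk$ vertices are lost. Every sum in Definition 2.1 for $X'$ is then at most $m^{4/5}/2+Rk\le|X'|^{4/5}$ in absolute value. ∎

Uniformity with $R\ge2$ has two standard consequences.

* **(U1)** For distinct $w_1,\dots,w_j\in X$ with $j\le R$, each sign pattern $(h(u,w_i))_{i\le j}$ is attained by $(2^{-j}+o(1))m$ vertices $u\in X$.
* **(U2)** For $g_1,g_2:X\to\mathbb C$, we have $|\mathbb E_{u,w}h(u,w)g_1(u)g_2(w)|\le o(1)\|g_1\|_2\|g_2\|_2$. Indeed, the fourth power of the operator norm of $h$ is at most $\mathbb E_{w,w'}(\mathbb E_uh(u,w)h(u,w'))^2\le m^{-1}+m^{-2/5}$.

The next proposition is the key to the paper. It is essential that the first term on the right has coefficient exactly $1$.

**Proposition 2.3.** *For every integer $q\ge1$ there is $R\ge2q$ such that the following holds. Let $X$ be $R$-uniform, with $m=|X|$ sufficiently large. There are a random clique $U\subseteq X$ and a random vector $z\in\mathbb Z^X$, whose laws depend only on the graph induced on $X$, such that*
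$$\sum_u|z_u|\le2q,\qquad \mathbb P[z=0]=O(m^{-q}),$$
*and such that every function $\psi$ from $X$ to the unit circle satisfies*
$$\Big|\mathbb E\prod_{u\in U}\psi(u)\Big|\le\mathbb E\prod_{u\in X}\psi(u)^{z_u}+O(m^{-q}).$$

*Proof.* Put $k=10q$, $r=4^{2k}$, $T=2^{r^2}$, and $R=rT$.

A set $J\subseteq X$ divides $X$ into *cells* according to the pattern $(h(u,w))_{w\in J}$. Let $\psi_J(u)$ be the average of $\psi$ over the cell of $u$, and let $\Phi(J)=\mathbb E_u|\psi_J(u)|^{2q}\in[0,1]$. By Jensen's inequality, $\Phi$ is increasing in $J$.

Let $J_1,\dots,J_T$ be independent, each consisting of $r$ independent uniform samples from $X$. Choose a cell of $J_1\cup\dots\cup J_T$ with probability proportional to its size. Sample $2q$ independent uniform vertices from it, and let $z$ be the sum of the first $q$ indicator vectors minus the sum of the last $q$. By (U1), $\mathbb P[z=0]=O(m^{-q})$. Moreover,
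$$M:=\mathbb E\prod_u\psi(u)^{z_u}=\mathbb E\,\Phi(J_1\cup\dots\cup J_T).$$

Let $U=(u_1,\dots,u_r)$ be a uniformly random ordered clique, and write $\mathcal A=\mathbb E\prod_i\psi(u_i)$. With respect to the uniform measure on $X^r$, the density of $U$ is $Z^{-1}\prod_{i<j}(1+h(u_i,u_j))$, where $Z=1+o(1)$ by (U1). Hence
$$\mathcal A=Z^{-1}\sum_\Gamma\tau_\Gamma,\qquad \tau_\Gamma=\mathbb E_{u\in X^r}\prod_{ij\in\Gamma}h(u_i,u_j)\prod_i\psi(u_i),\tag{2.1}$$
where $\Gamma$ ranges over graphs on $[r]$. Let $\mu=\mathbb E_u\psi(u)$ and $V=1-|\mu|^2$. Note that $M\ge\Phi(\emptyset)=(1-V)^q$. Let $V_0>0$ be sufficiently small in terms of $r$.

**Case 1: $M\le T^{-2}$.** By Ramsey's theorem, each $\Gamma$ contains a clique or an independent set of size $2k$.

Suppose it contains a clique. Split the clique into two halves and fix all other variables. What remains has the form $\mathbb E\,\alpha(a)\beta(w)\prod_{i,j\le k}h(a_i,w_j)$, with $a,w\in X^k$ and $|\alpha|,|\beta|\le1$. By Cauchy–Schwarz, its squared modulus is at most
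$$\mathbb E_{a,a'\in X^k}\Big|\mathbb E_{w\in X}\prod_ih(a_i,w)h(a_i',w)\Big|^k\le O(m^{-k})+m^{-k/5}.$$
The first term accounts for tuples $(a,a')$ in which every vertex occurs an even number of times. Thus $\tau_\Gamma=O(m^{-q})$.

Suppose instead that $\Gamma$ contains an independent set of size $2k$. Fix the other variables, and let $J$ be the set of their values. The remaining average is a product of $2k$ factors, each of modulus at most $\mathbb E_u|\psi_J(u)|\le\Phi(J)^{1/(2q)}$. Thus $|\tau_\Gamma|\le\mathbb E\,\Phi(J_1)^2$.

Now write $\Phi_i=\Phi(J_i)$. We have $\sum_i\Phi_i^2\le\max_i\Phi_i+\sum_{i\ne j}\Phi_i\Phi_j$. Taking expectations gives
$$T\,\mathbb E\Phi_1^2\le M+T^2M^2\le2M.$$
Since (2.1) yields $|\mathcal A|\le(T/2)\max_\Gamma|\tau_\Gamma|$, we obtain $|\mathcal A|\le M+O(m^{-q})$.

**Case 2: $M>T^{-2}$ and $V\ge V_0$.** By (U2), $\tau_\Gamma=o(1)$ whenever $\Gamma$ has an edge. Therefore
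$$|\mathcal A|\le|\mu|^r+o(1)\le(1-V_0)M+o(1)\le M.$$

**Case 3: $V<V_0$.** Put $g=\psi-\mu$, so that $\|g\|_2^2=V$. By (U1), each vertex $u_i$ of $U$ has density $1+o(1)$, and each pair $(u_i,u_j)$ has density $(1+o(1))(1+h(u_i,u_j))$. Together with (U2), this gives
$$\mathbb E|g(u_i)|^2=(1+o(1))V,\qquad \mathbb Eg(u_i)=o(\sqrt V),\qquad \mathbb Eg(u_i)\overline{g(u_j)}=o(V)\quad(i\neq j).$$
Thus $\sum_ig(u_i)$ has variance $(r+o(1))V$. Next,
$$\prod_i\psi(u_i)=\mu^r+\mu^{r-1}\sum_ig(u_i)+O_r\Big(\sum_{i<j}|g(u_i)||g(u_j)|\Big),$$
and the last term has $L^2$ norm $O_r(V)$. For small $V_0$, the product therefore has variance at least $rV/2\ge2qV$. This variance equals $1-|\mathcal A|^2$, so
$$|\mathcal A|^2\le1-2qV\le(1-V)^{2q}\le M^2.\qquad∎$$

## 3. Proof of Theorem 1.2

We begin with the derivatives of the chromatic polynomial. For a pair of vertices $e$, let $y_e=1$ if $e$ is a *non-edge* and $y_e=0$ otherwise. Grouping colorings by their color classes gives
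$$P_G(x)=\sum_\pi(x)_{|\pi|}\prod_{e\text{ inside a part of }\pi}y_e,$$
where $\pi$ ranges over partitions of the vertex set. This is multilinear in $y$. Write $\partial_e=\partial/\partial y_e$ and $\partial_E=\prod_{e\in E}\partial_e$. Applying $\partial_E$ retains exactly the partitions in which each component of $E$ lies inside a part. Here isolated vertices count as components. The following is immediate.

**Lemma 3.1.** *If some edge of $G$ outside $E$ has both ends in one component of $E$, then $\partial_EP_G=0$. Otherwise $\partial_EP_G=P_{G/E}$. Here the vertices of $G/E$ are the components of $E$, and two are adjacent if $G$ has an edge between them.*

Fix the parameters
$$q=30(A+2),\quad D=40(A+2),\quad \ell=\lceil(\log n)^{2/3}\rceil,\quad K=2\lfloor n^{1/20}\rfloor,\quad s=\lfloor n^{1/4}\rfloor,$$
and take $R$ from Proposition 2.3.

Let $\Lambda$ be a linear functional on the polynomials in $\mathbb F_p[\sigma]$ of degree at most $KD$. We say that $\Lambda$ has a *recurrence of order $r$* if there is $\mu\ne0$ of degree at most $r$ such that $\Lambda(\mu\sigma^i)=0$ for $0\le i\le KD-r$. Given a linear map $\theta:\mathbb F_p[x]\to\mathbb F_p$, define $\Lambda_N$ by
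$$\Lambda_N(\sigma^i)=\theta\big((x)_{N-i}\big),\qquad0\le i\le KD.$$

**Proposition 3.2.** *Let $p>n$. Suppose that for every integer $N\in[n/(3\ell),n]$, the functional $\Lambda_N$ has no recurrence of order at most $D$. Then*
$$\mathbb E_t\big|\mathbb E\,e_p(t\,\theta(P_G))\big|=O(n^{-A-1}).$$

We postpone the proof and first derive the theorem.

*Proof of Theorem 1.2.* Let $\theta_0$ be a nonzero linear functional on $\mathbb F_p[x]/(f)$. Let $\theta(P)$ be $\theta_0$ applied to the quotient of $P$ by $(x)_b$. By Fourier inversion, with the functionals $\theta_0$ grouped into lines, it suffices to verify the hypothesis of Proposition 3.2 for each such $\theta$. Note that $N-KD\ge b$.

Suppose that $\mu=\sum_{j\le r}\mu_j\sigma^j$ is a recurrence of order $r\le D$. Put $\phi(x)=\sum_j\mu_j(x)_{r-j}$. This is a nonzero polynomial, say of degree $d\le D$ with leading coefficient $c$. The recurrence says that
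$$\theta\big((x)_k\,\phi(x-k)\big)=0\qquad\text{for }N-KD\le k\le N-r.$$
Put $\phi_j(x)=(x)_j\,\phi(x-j)$. Replacing $k$ by $k+j$, we get
$$\theta_0\big((x-b)_{k-b}\,\phi_j(x-k)\big)=0\qquad\text{for }0\le j<\kappa,\quad N-KD\le k\le N-D-\kappa.$$
The factor $(x-b)_{k-b}$ is a unit modulo $f$. We will therefore have a contradiction once we find $k$ in this range such that the $\phi_j(x-k)$ span $\mathbb F_p[x]/(f)$.

For indeterminates $x_1,\dots,x_\kappa$, write
$$\det(\phi_j(x_i))=H(x_1,\dots,x_\kappa)\prod_{i<i'}(x_{i'}-x_i).$$
The top homogeneous part of $H$ is $c^\kappa(x_1\cdots x_\kappa)^d$. Let $\lambda_1,\dots,\lambda_\kappa$ be the roots of $f$. The determinant of the coefficient vectors of the $\phi_j(x-k)\bmod f$ equals $H(\lambda_1-k,\dots,\lambda_\kappa-k)$. This is clear for indeterminate $\lambda_i$, and follows in general by specialization. As a polynomial in $k$, it is nonzero of degree $\kappa d$. Our range contains more than $\kappa D$ distinct residues, so a suitable $k$ exists. ∎

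Two more tools are needed for Proposition 3.2. For a finite set $S$, define a random vector $\zeta\in\mathbb F_p^S$ as follows. Toss one fair coin, and declare each coordinate *active* independently with probability $1/32$. Inactive coordinates are $0$. Active coordinates are independent, and are uniform in $\{\pm1\}$ on heads and uniform in $\mathbb F_p$ on tails. The next lemma is a form of Halász's level set argument.

**Lemma 3.3.** *For every $d\in\mathbb F_p^S$,*
$$\mathbb E_t\prod_{v\in S}|\cos(\pi td_v/p)|\le\mathbb E_t\,\mathbb E\,e_p(t\,\zeta\cdot d).$$

*Proof.* Let $w=|\operatorname{supp}d|$ and $\Psi(t)=\sum_v\sin^2(\pi td_v/p)$. Then $\sqrt\Psi$ is subadditive, and $\Psi$ has mean $w/2$ on $\mathbb F_p$.

Let $L(a)=\{t\in\mathbb F_p:\Psi(t)\le a\}$, so that $0\in L(a)$ and $L(a)+L(a)\subseteq L(4a)$. If $4a<w/2$, then $L(4a)\ne\mathbb F_p$, and the Cauchy–Davenport theorem gives $|L(4a)|-1\ge2(|L(a)|-1)$. Hence, for all $a\ge0$,
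$$\mathbb P_t[\Psi\le a]\le\tfrac12\mathbb P_t[\Psi\le4a]+\tfrac12\mathbf 1[a\ge w/8].$$
Integrating against $\frac12e^{-a/2}\,da$, we find
$$\mathbb E_t\prod_v|\cos(\pi td_v/p)|\le\mathbb E_te^{-\Psi/2}\le\tfrac12\mathbb E_te^{-\Psi/8}+\tfrac12e^{-w/16}.$$
On heads, $\mathbb E\,e_p(t\zeta\cdot d)=\prod_v(1-\frac1{16}\sin^2(\pi td_v/p))\ge e^{-\Psi(t)/8}$. On tails, it equals $(31/32)^w\ge e^{-w/16}$. ∎

The second tool is proved in Appendix B.

**Proposition 3.4.** *Suppose that $\Lambda$ has no recurrence of order at most $D$, and that $1/p\le\delta\le1/K$. Let $g_1,\dots,g_K$ be independent random polynomials of degree at most $D$. Suppose that each $g_i$ lies in any given subspace of codimension $j$ with probability at most $\delta^j$, and that at least four of them are uniform. Then*
$$\big|\mathbb E\,e_p(\Lambda(g_1\cdots g_K))\big|=O_D\big(K(K\delta)^{D/2}\big).$$

*Proof of Proposition 3.2.* We reveal pairs of $G$ adaptively, so the unrevealed $y_e$ always remain independent and uniform. Some vertices will be designated as *centers*. We maintain a polynomial $F$ in the variables $y$, starting from $F=\theta(P_G)$. We only ever differentiate it along pairs joining a center to a non-center.

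Let $\mathcal F$ denote the information available so far, and put
$$B=\mathbb E_t\big|\mathbb E[e_p(tF)\mid\mathcal F]\big|.$$
If the process aborts, we set $B=1$. Revealing further pairs cannot decrease $\mathbb EB$. Our goal is to bound the initial value of $B$.

**Step 1: Moves and runs.** Let $v$ be a center, and let $X$ be an $R$-uniform set of at least $n^{1/30}$ non-centers. Suppose that $G[X]$ is revealed and that all pairs from $v$ to $X$ are unrevealed. A *move* samples $z$ from Proposition 2.3, aborting if $z=0$. It then reveals $y_{vu}$ for $u\in\operatorname{supp}z$, and replaces $F$ by
$$\sum_uz_u(1-2y_{vu})\,\partial_{vu}F,$$
with the revealed values treated as constants. We call $\operatorname{supp}z$ the *support* of the move, and choose one vertex in it as the *leaf*. The coefficient of the leaf is nonzero in $\mathbb F_p$.

We claim that the new value $B'$ satisfies
$$B\le\mathbb E[B'\mid\mathcal F]+O(n^{-A-2}).\tag{3.1}$$
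Put $d_u=(1-2y_{vu})\partial_{vu}F$. If $uu'$ is an edge in $X$, then $\partial_{vu}\partial_{vu'}F=0$ by Lemma 3.1. So for a clique $U\subseteq X$, flipping all the pairs from $v$ to $U$ changes $F$ by exactly $\sum_{u\in U}d_u$. This flip preserves the conditional law of $G$. Hence
$$\mathbb E[e_p(tF)\mid\mathcal F]=\mathbb E\Big[e_p(tF)\,\mathbb E_U\prod_{u\in U}e_p(td_u)\;\Big|\;\mathcal F\Big].$$
For each $G$ and $t$, apply Proposition 2.3 with $\psi(u)=e_p(td_u)$. The modulus of the right side is then at most $\mathbb E[e_p(t\sum_uz_ud_u)\mid\mathcal F]+O(n^{-q/30})$. This proves (3.1).

A *run* of length $j\le3\ell$ starts from a center $v$ and a set $X$ of non-centers, with all pairs from $v$ to $X$ unrevealed. We abort if $|X|<n^{1/25}$. Otherwise we reveal $G[X]$ and repeat the following $j$ times.

1. Replace $X$ by an $R$-uniform subset of at least half its size, aborting if there is none.
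2. Make a move.
3. Keep only those vertices of $X$ outside the support which are non-adjacent to the leaf and adjacent to every other vertex of the support.

By (U1), each round shrinks $X$ by a factor of at most $2^{2q+2}$. So $|X|\ge n^{1/30}$ throughout. The supports in a run are disjoint, and its leaves form an independent set.

**Step 2: Building classes.** A *class* will consist of a center and the leaves of its runs.

We first build $K$ *gadgets*. Each has $D$ classes called *hubs*, denoted $H_1,\dots,H_D$. It also has, for each $0\le j\le D$, exactly $s+j$ classes called *spokes of type $j$*. For $j\geq1$, these are the spokes *of* $H_j$. Each hub and each spoke is assigned its own block of $s$ vertices. The blocks occupy $O(Ks^2)=o(n)$ vertices in total.

For a hub or a spoke of type $0$, take any vertex of its block as the center, and perform a run of length $\ell$ on the rest of the block. For a spoke of type $j\ge1$, first reveal the pairs between its block and $H_j$. Then do the same using only the vertices of the block which have no neighbor in $H_j$. There are $n^{1/4-o(1)}$ such vertices w.o.p.

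Let $n'$ be the number of vertices not yet in a class. Write $n'-K=(2\ell+1)N_0+\rho$ with $0\le\rho\le2\ell$. Partition these vertices into sets with
$$|V_0|=N_0,\qquad|V_1|=\ell N_0+K/2,\qquad|V_2|=\ell N_0+K/2+\rho.$$
We require that the unused block vertices of half the gadgets lie in $V_1$, and those of the other half lie in $V_2$. Accordingly, we say that a gadget is on *side* $1$ or $2$.

Each $v\in V_0$ in turn becomes the center of an *ordinary* class, as follows.

1. Perform a run of length $\ell$ on the vertices of $V_1$ not yet in a class.
2. Reveal the pairs between its leaves and the vertices of $V_2$ not yet in a class. These pairs were previously unrevealed.
3. Perform a second run on those of the latter vertices which have no neighbor among the leaves. There are at least $n^{1/20-o(1)}$ of them w.o.p. This run has length $\ell$, except for the last $v$, when it has length $\ell+\rho$.

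At the end there are $N\ge n/(3\ell)$ classes. Exactly $K/2$ vertices of each of $V_1,V_2$ lie in no class. Call these sets $W_1,W_2$, and put $W=W_1\cup W_2$.

We have made at most $n$ moves. By (3.1), the initial value of $B$ is at most $\mathbb EB+O(n^{-A-1})$. By Lemma 2.2 and Proposition 2.3, we have aborted with probability $O(n^{-A-1})$.

**Step 3: Adjacency between classes.** The *core* of a class is its set of leaves, omitting the last leaf of each run. Consider two classes which are not a hub and one of its spokes. At least $(\ell-1)^2$ pairs between their cores are unrevealed:

* For two gadget classes, all pairs between them are unrevealed.
* For a gadget class on side $i$, all pairs from it to $V_{3-i}$ are unrevealed.
* For two ordinary classes, the pairs between the $V_2$-leaves of the earlier one and the $V_1$-leaves of the later one are unrevealed.

Reveal these core pairs. Since $n^22^{-(\ell-1)^2}=n^{-\omega(1)}$, w.o.p.
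$$\text{any two cores are joined by an edge, except for a hub and one of its spokes.}\tag{3.2}$$

Next, for $i=1,2$, reveal the pairs between $W_{3-i}$ and the leaves of the gadgets on side $i$. Say that $u\in W_{3-i}$ *suits* such a gadget if both of the following hold:

* $u$ has a neighbor among the leaves of every hub;
* for every type, at least $s2^{-\ell-1}$ spokes of that type have no leaf adjacent to $u$.

These events are independent over pairs consisting of a vertex and a gadget, and each has probability $1-o(1)$. So w.o.p. each of the two resulting bipartite graphs has minimum degree at least $K/4$, and hence has a perfect matching. We abort if this or (3.2) fails.

Each $u\in W$ is now matched to its own gadget, which it suits. Let $S_u$ be the set of centers of those spokes in this gadget which have no leaf adjacent to $u$. All pairs from $u$ to $S_u$ are unrevealed.

**Step 4: Absorbing the remaining vertices.** From now on, identities are asserted for graphs consistent with $\mathcal F$. Expand $F$ as a linear combination of terms $\partial_E\theta(P_G)$, where $E$ contains one pair from each move.

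Suppose that a move which is not last in its run contributes a pair $vu$, where $u$ is not its leaf. Then $u$ is adjacent to the entire support of the next move. By Lemma 3.1, the term vanishes, as do all its further derivatives along pairs at centers. So we may restrict to terms in which every center is joined to its whole core.

It follows from (3.2) and Lemma 3.1 that $\partial_{uv}\partial_{uv'}F=0$ for distinct $v,v'\in S_u$. Thus $F$ is affine in the variables $(y_{uv})_{v\in S_u}$. The same is true after further differentiation at other vertices of $W$.

Condition on all other variables and put $d_v=\partial_{uv}F$. The average of $e_p(tF)$ over $(y_{uv})_{v\in S_u}$ has modulus $\prod_v|\cos(\pi td_v/p)|$. We apply Lemma 3.3 to each $u\in W$ in turn, with independent vectors $\zeta_u\in\mathbb F_p^{S_u}$. This gives
$$B\le\mathbb E_t\big|\mathbb E[e_p(tF^*)\mid\mathcal F]\big|,\qquad F^*=\prod_{u\in W}\Big(\sum_{v\in S_u}\zeta_{uv}\partial_{uv}\Big)F,\tag{3.3}$$
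where the inner expectation includes the $\zeta_u$.

**Step 5: Computing $F^*$.** Consider a nonzero term $\partial_E\theta(P_G)$ in the expansion of $F^*$. We claim that no vertex is joined by $E$ to two centers. By (3.2) and Lemma 3.1, the two classes would have to be a hub and one of its spokes. But the center of a hub is joined only to its own block. The center of a spoke is joined only to its own block or to the vertex of $W$ matched to the gadget, and that vertex lies outside all blocks of the gadget. This proves the claim.

Each $u\in W$ is joined to a center in $S_u$, so no move uses it. The support of any move consists of its leaf, leaves of later moves, and vertices of $W$. By backward induction, *every move uses its leaf*.

Therefore the components of $E$ are the $N$ classes, with each $u\in W$ added to one spoke of its gadget. By construction, no component contains an edge of $G$ outside $E$. So $\partial_EP_G=P_{G/E}$.

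The complement of $G/E$ consists of disjoint stars and isolated vertices. Each star joins a hub to its spokes, omitting any spoke which received a vertex of $W$. Hence $P_{G/E}=\sum_im_i\,(x)_{N-i}$, where $m_i$ is the number of $i$-edge matchings in this complement.

The generating function $\sum_im_i\sigma^i$ is a product over gadgets. A gadget contributes $\beta_j$ if its vertex of $W$ joined a spoke of type $j$, where
$$\beta_0=\prod_{i=1}^D\big(1+(s+i)\sigma\big),\qquad\beta_j=\beta_0-\frac{\sigma\beta_0}{1+(s+j)\sigma}\quad(1\le j\le D).$$
The residues $s+1,\dots,s+D$ are distinct and nonzero. By Lagrange interpolation, $\beta_0,\dots,\beta_D$ is a basis for the polynomials of degree at most $D$. We conclude that
$$F^*=\gamma\,\Lambda_N\Big(\prod_{u\in W}g_u\Big),\qquad g_u=\sum_{j=0}^D\Big(\sum_{v\in S_u\text{ of type }j}\zeta_{uv}\Big)\beta_j,$$
where $\gamma\ne0$ is the product of the coefficients of the leaves.

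Finally, condition on the coins and the active coordinates of the $\zeta_u$. With overwhelming probability, at least four coins show tails, and for every $u$ and $j$ at least $s2^{-\ell-7}$ coordinates of type $j$ are active.

In that case $g_u$ is uniform on tails. On heads, its coordinates in the basis $(\beta_j)$ are independent sums of between $n^{1/4-o(1)}$ and $p-1$ random signs. Either way, the coordinates are independent and have atoms of size at most $\delta=n^{-1/10}$. So $g_u$ lies in any given subspace of codimension $j$ with probability at most $\delta^j$.

Proposition 3.4, applied to $t\gamma\Lambda_N$, bounds (3.3) by $O(K(K\delta)^{D/2})+n^{-\omega(1)}=O(n^{-A-1})$. Together with Step 2, this completes the proof. ∎

## Appendix A. Proof of Theorem 1.1

We pass from roots modulo primes to Galois orbits by the method of [BV19]. The analytic input is the following prime ideal theorem. It combines the zero-free half-plane of [CT26, Theorem 1.1] with the effective estimate of [FSW26, Theorem 1.1], and is recorded in this form in [CGHN26, Section 3.1].

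**Proposition A.1.** *Let $L$ be a number field with discriminant $\Delta_L$, and let $\pi_L(Y)$ be the number of its prime ideals of norm at most $Y$. For $Y>2$, with an absolute implied constant,*
$$\pi_L(Y)=\operatorname{Li}(Y)+O\big(Y^{31/32}(\log|\Delta_L|+[L:\mathbb Q]\log Y)\big).$$

We also use three classical facts.

* Every root of $P_G$ has modulus at most $8n$ [Sok01].
* We have $\chi\le n/\log n$ w.o.p. [Bol88, SS87].
* A $6$-transitive permutation group contains the alternating group [Cam81]. This relies on the classification of finite simple groups, which is not needed for irreducibility.

*Proof of Theorem 1.1.* The rational roots of $P_G$ are exactly $0,\dots,\chi-1$. If one of them, say $j$, is a multiple root, then $P_G^{[j+1]}(j)=0$. For each $j$ with $j+1\le n/\log n$, this has probability $n^{-\omega(1)}$. To see this, apply Theorem 1.2 with $b=j+1$, $f=x-j$, and $p$ arbitrarily large. So w.o.p. $Q_G=P_G/(x)_\chi$ has no rational roots and has degree at least $6$.

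Let $\Omega$ be the set of irrational roots of $P_G$. Let $\Sigma_1\subseteq\Omega$ be the set of multiple roots, and let $\Sigma_2$ be the set of $6$-tuples of distinct elements of $\Omega$. Write $o_i$ for the number of Galois orbits on $\Sigma_i$.

For a prime $p>n$, let $N_1(p)$ count the multiple roots of $P_G\bmod p$ in $\mathbb F_p\setminus\{0,\dots,n\}$. Let $N_2(p)$ count the $6$-tuples of distinct roots in the same set.

Call $p$ *good* if $p>n$ and $p$ does not divide the discriminant of $\prod_{\omega\in\Omega\cup\{0,\dots,n\}}(x-\omega)$. All but $O(n^3)$ primes are good. For good $p$, the elements of $\Omega\cup\{0,\dots,n\}$ remain distinct modulo a prime above $p$. Hence Frobenius has at most $N_i(p)$ fixed points on $\Sigma_i$.

For an orbit $O\subseteq\Sigma_i$, let $L_O$ be the field generated by the coordinates of one of its elements. Then $[L_O:\mathbb Q]=|O|$. For good $p$, the number of prime ideals of norm $p$ in $L_O$ equals the number of Frobenius fixed points on $O$.

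Each $\mathbb Q(\omega)$ has root discriminant at most $(16n)^n$, and root discriminants are submultiplicative in composita. Therefore $\log|\Delta_{L_O}|\le6|O|\,n\log(16n)$.

Take $Y=n^{32(A+9)}$ and sum Proposition A.1 over the orbits, noting that $|\Sigma_i|\le n^6$. Prime ideals of higher degree, and those above primes which are not good, contribute $O(n^6(\sqrt Y+n^3))$. Thus, for every graph $G$,
$$o_i\operatorname{Li}(Y)\le\sum_{n<p\le Y}N_i(p)+O\big(n^8Y^{31/32}\big).\tag{A.1}$$

Now apply Theorem 1.2 with $b=0$ and error at most $Y^{-7}$. We take $f=(x-\lambda)^2$ for $N_1$, and $f=\prod_{j=1}^6(x-\lambda_j)$ for $N_2$. For $n<p\le Y$, this gives
$$\mathbb EN_1(p)\le2/p,\qquad\mathbb EN_2(p)\le1+1/Y.$$
Take expectations in (A.1) and use Proposition A.1 for $L=\mathbb Q$. We obtain
$$\mathbb Eo_1=o(n^{-A}),\qquad\mathbb Eo_2\le1+o(n^{-A}).$$

The first estimate shows that, with probability $1-o(n^{-A})$, the polynomial $Q_G$ is squarefree and $|\Omega|=n-\chi\ge6$. On this event $o_2\ge1$. The second estimate then gives
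$$\mathbb P[o_2\ge2]\le\mathbb Eo_2-\mathbb P[o_2\ge1]=o(n^{-A}).$$
So with probability $1-o(n^{-A})$, the Galois group is $6$-transitive on the $n-\chi$ distinct roots of $Q_G$. In that case $Q_G$ is irreducible, and its Galois group contains $\mathrm{Alt}(n-\chi)$. ∎

## Appendix B. Proof of Proposition 3.4

Homogenizing, we identify polynomials of degree at most $d$ with the space $\mathcal S_d$ of binary forms of degree $d$. For $\Lambda'\in\mathcal S_M^*$ and $g\in\mathcal S_d$, define $g\Lambda'\in\mathcal S_{M-d}^*$ by $(g\Lambda')(h)=\Lambda'(gh)$. A nonzero form $\mu$ with $\mu\Lambda'=0$ is an *annihilator* of $\Lambda'$. The hypothesis says that $\Lambda$ has no annihilator of degree at most $D$.

**Lemma B.1.** *Let $\Lambda'\in\mathcal S_M^*$ with $M\ge4D$, and let $\mu$ be an annihilator of least degree. Then $\mu$ divides every annihilator $\mu'$ of degree at most $2D$.*

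*Proof.* Write $\mu=\nu a$ and $\mu'=\nu a'$ with $a,a'$ coprime. The ideal $(a,a')$ contains all forms of degree at least $\deg a+\deg a'$. In particular, it contains all forms of degree $M-\deg\nu$. Hence $\nu\Lambda'=0$, and minimality forces $a$ to be constant. ∎

*Proof of Proposition 3.4.* Reorder so that the last four $g_i$ are uniform. For $0\le i\le K-4$, put $\Lambda^{(i)}=g_1\cdots g_i\Lambda$. Let $\mu_i$ be an annihilator of $\Lambda^{(i)}$ of least degree, chosen by a fixed rule. Some $g_i$ is zero with probability at most $K\delta^{D+1}$.

Suppose that no $g_i$ is zero and that $\deg\mu_{K-4}\le D/2$. Let $i$ be the last index with $\deg\mu_i>D$, which exists since $\deg\mu_0>D$. For $i\le j<K-4$, the form $g_{j+1}\mu_{j+1}$ annihilates $\Lambda^{(j)}$ and has degree at most $2D$. By Lemma B.1, it is divisible by $\mu_j$. Therefore $\deg\mu_i\le2D$ and
$$\mu_i\mid g_{i+1}\cdots g_{K-4}\,\mu_{K-4}.$$

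Consequently, some irreducible factors of $\mu_i$, counted with multiplicity and of total degree $e>D/2$, can be assigned to indices $j>i$ so that each $g_j$ is divisible by the product assigned to it.

Condition on $g_1,\dots,g_i$. There are at most $4^D$ choices of factors, and at most $K^e$ assignments for each choice. The multiples of a form of degree $d\le D$ have codimension $d$ in $\mathcal S_D$. So each assignment succeeds, with all $g_j$ nonzero, with probability at most $\delta^e$. Summing over $i$ gives
$$\mathbb P[\deg\mu_{K-4}\le D/2]\le K\delta^{D+1}+4^DK(K\delta)^{D/2}.$$

Now fix $\Lambda'=\Lambda^{(K-4)}\in\mathcal S_{4D}^*$ with $\deg\mu_{K-4}>D/2$. By Lemma B.1, the subspace $\{g\in\mathcal S_D:g\Lambda'=0\}$ has codimension greater than $D/2$. So the pairing $(h,g)\mapsto\Lambda'(hg)$ on $\mathcal S_{3D}\times\mathcal S_D$ has rank greater than $D/2$. Its kernel $\mathcal N\subseteq\mathcal S_{3D}$ therefore has codimension greater than $D/2$. Averaging over $g_K$ gives
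$$\mathbb E\,e_p\big(\Lambda'(g_{K-3}g_{K-2}g_{K-1}g_K)\big)=\mathbb P[g_{K-3}g_{K-2}g_{K-1}\in\mathcal N].$$

A nonzero element of $\mathcal S_{3D}$ has at most $3^{3D}(p-1)^2$ ordered factorizations into three forms of degree $D$. It thus occurs as this product with probability at most $27^D/|\mathcal S_{3D}|$. The last probability is therefore at most $3p^{-D-1}+27^Dp^{-D/2}$. Since $1/p\le\delta$, the proposition follows. ∎
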